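# The Power of Valid Tests for the Extent of Interference

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hypothesis that each outcome depends only on the treatments in a given neighborhood is not sharp. It is usually tested by conditioning on units and assignments for which it becomes sharp. We determine how much power such tests can have, and how much any finite-sample valid test can have. Against an additive effect with one source per unit, and optimizing over all designs, the effective sample size is a graph invariant. It is an independence number for conditional randomization tests, a Lovász number when the hypothesis is stated without potential outcomes, and a fractional clique cover number for all valid tests. These formulas give the detection rate on every network, and the exact asymptotic power when no neighborhood dominates. For a unit's own effect under spatial interference, the efficiency of conditioning is the optimal sphere packing density. A polynomial-time test has an effective sample size at least that of every conditional test, although nearly optimal tests, conditional or not, are NP-hard to carry out. For spillovers from arbitrarily many sources under independent fair coins, we determine the detection rate up to logarithmic factors for every network and every linear pattern.

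## 1. Introduction

Experimenters who suspect interference often want to know how far it reaches. The natural null hypothesis allows a unit's outcome to depend in any way on the treatments in its neighborhood, and on no others. This leaves most potential outcomes unknown, so the Fisher randomization test does not apply.

The standard remedy is to condition on focal units and on assignments for which their outcomes can be imputed (Aronow, 2012; Athey et al., 2018; Basse et al., 2019). Puelz et al. (2022) identify these conditioning events with bicliques of a null exposure graph. They close by asking how much data conditioning discards, which design is best, and when the tests can be run efficiently. Answering these questions requires a benchmark, namely the power of the best valid test under the best design.

In this paper, we compute that benchmark. Suppose that each unit receives an additive effect $\tau$ from one treatment outside its neighborhood. We show that the best worst-case power is governed by $\tau\sqrt n$, where the effective sample size $n$ is an invariant of a graph on the units. Three classical invariants correspond to three classes of tests (Theorem 1).

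This result has three main consequences. First, it gives the cost of conditioning exactly. For a unit's own effect, conditioning loses nothing on perfect graphs, about 9% of the effective sample in the plane, and almost all of it on dense random networks. Second, independent fair coins attain the optimal effective sample size on every network. Finally, a semidefinite program produces a valid test whose effective sample size is at least that of every conditional test, whereas the other two benchmarks cannot be approached efficiently unless NP $\subseteq$ BPP (Theorem 3).

Most spillovers have many sources, such as all friends of friends, and cliques then no longer describe the problem. Our second main result (Theorem 4) treats every linear spillover pattern. It shows that, up to logarithmic factors, the only null behavior that can hide such a spillover is a common response to linear indices of the treatments that the responding units nearly observe.

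Section 2 gives the setup and Section 3 defines the graphs. Section 4 presents the test, and Section 5 the results on power and computation. Section 6 evaluates the cost of conditioning. Section 7 treats general linear spillovers. All proofs are in the Appendix.

## 2. Overview of testing under interference and problem setup

### 2.1. Setup and notation

There are $N$ units and $J$ binary treatments, coded as $z\in\{-1,1\}^J$. The assignment $Z$ is drawn from a design chosen by the experimenter. *Fair coins* means the uniform design. Unit $i$ has potential outcomes $Y_i(z)\in\mathbb R$ and a known neighborhood $\mathcal N_i\subseteq\{1,\dots,J\}$. We test

$$H_0:\quad Y_i(z)=Y_i(z')\ \text{ for all } i \text{ and all } z,z' \text{ that agree on } \mathcal N_i. \tag{1}$$

Until Section 7, each unit also has a *source* $s(i)\notin\mathcal N_i$, the treatment suspected of affecting it. Different units may share a source. Put $\mathcal M_i=\mathcal N_i\cup\{s(i)\}$. For a set $U$ of units, $\mathcal N(U)$, $\mathcal M(U)$ and $s(U)$ denote the corresponding unions. The level is $\alpha\in(0,1/2)$, and $q_\alpha=\Phi^{-1}(1-\alpha)$.

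**Example 1 (Extent of interference).** Units and treatments sit at the nodes of a network. The set $\mathcal N_i$ holds the treatments within $k$ hops of $i$, and the source lies farther away.

**Example 2 (Own effect under arbitrary spillovers).** Let $\mathcal G$ be an undirected network, let $\mathcal N_i$ be the neighbors of $i$, and let $s(i)=i$. This is also a case of Example 1 with $k=1$: place outcomes and treatments on separate nodes, and link outcome $i$ to the treatments in $\mathcal N_i$.

### 2.2. Null hypotheses and alternatives

A *kernel* $(Q_z)$ specifies the law of the outcome vector under each assignment.

**Definition 1 (Null kernels and validity).** A kernel is a *potential-outcome null* if $Q_z$ is the law of $Y(z)$ for some random schedule satisfying (1). It is a *distributional null* if, for every set $U$ of units, the marginal of $Q_z$ on $U$ depends only on $z_{\mathcal N(U)}$. A possibly randomized test is *valid* if it rejects with probability at most $\alpha$ under every potential-outcome null. It is *distributionally valid* if the same holds under every distributional null.

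Validity is the usual design-based requirement, with no restriction on the size of the outcomes. The distributional null states the hypothesis without counterfactuals, in the spirit of Dawid (2000). Every potential-outcome null is a distributional null. Both classes are preserved when a function is applied to each outcome separately.

No test has uniform power against all departures from (1) (Gao et al., 2026), so the alternative must be restricted. Like Puelz et al. (2022), we study an additive effect:

$$Y_i=G_i+\tau Z_{s(i)},\qquad \tau>0. \tag{2}$$

The *baseline* $G$ follows an unknown null kernel, scaled so that $E(G_i^2\mid Z=z)\le1$ for all $i$ and $z$. We take baselines to be *local*: under each $Q_z$, the vectors $G_U$ and $G_{U'}$ are independent when $\mathcal M(U)\cap \mathcal M(U')=\emptyset$. Examples include independent standard normal noise and every fixed schedule in $[-1,1]$ that satisfies (1). Locality makes the impossibility results stronger. Among the positive results, only Theorem 1(c) uses it.

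### 2.3. Conditional randomization tests: A review

A conditioning mechanism draws a pair $C=(U,\mathcal Z)$ given $Z$, such that $Z\in\mathcal Z$ and all assignments in $\mathcal Z$ agree on $\mathcal N(U)$. A *conditional test* rejects with probability $\phi_C(Z,Y_U)$, where

$$E\{\phi_C(Z,y_U)\mid C\}\le\alpha\quad\text{for every fixed } y_U. \tag{3}$$

This covers the focal-unit and biclique tests of (1), with any mechanism and any statistic. Under a distributional null, $Y_U$ is independent of $Z$ given $C$, so conditional tests are distributionally valid.

We compare three minimax powers. Each is a supremum over all designs and over the tests listed below, of the infimum of the power over the baselines listed below.

| Minimax power | Tests | Baselines |
|---|---|---|
| $\Pi_{\rm c}(\tau)$ | conditional | potential-outcome |
| $\Pi_{\rm d}(\tau)$ | distributionally valid | distributional |
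| $\Pi_{\rm v}(\tau)$ | valid | potential-outcome |

## 3. Sight graphs and their invariants

**Definition 2 (Sight graphs).** Unit $k$ *sees* unit $i$ if $s(i)\in\mathcal M_k$. The graph $\mathcal H_1$ joins two distinct units if at least one sees the other. The graph $\mathcal H_2$ joins them if each sees the other.

**Definition 3 (Effective sample sizes).** Each of $n_{\rm c},n_{\rm d},n_{\rm v}$ is the maximum of $\sum_i w_i$ over a set of nonnegative weights.

* For $n_{\rm c}$, the vector $w$ is the indicator of an independent set of $\mathcal H_1$.
* For $n_{\rm d}$, there is a matrix $X\succeq ww^\top$ with $X_{ii}=w_i$, and with $X_{ik}=0$ on the edges of $\mathcal H_2$.
* For $n_{\rm v}$, the weights sum to at most one on every clique of $\mathcal H_2$.

Thus $n_{\rm c}$ is the independence number of $\mathcal H_1$, while $n_{\rm d}$ and $n_{\rm v}$ are the Lovász number and the fractional clique cover number of $\mathcal H_2$. The three sets of weights are nested, so $n_{\rm c}\le n_{\rm d}\le n_{\rm v}$ (Grötschel et al., 1988; Lovász and Schrijver, 1991).

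We use two dual descriptions. By linear programming duality, the cliques $K$ of $\mathcal H_2$ carry weights $\lambda_K\ge0$ with

$$\sum_{K\ni i}\lambda_K=1\ \text{ for all } i,\qquad \sum_K\lambda_K=n_{\rm v}. \tag{4}$$

Equality in the first sum can be arranged because subsets of cliques are cliques. By Lovász (1979, Theorem 3), there is a symmetric matrix $A$ with

$$\lambda_{\max}(A)=n_{\rm d},\qquad A_{ik}=1\ \text{ if } i=k \text{ or if } i,k \text{ are nonadjacent in }\mathcal H_2. \tag{5}$$

**Example 1 (cont.).** Take a ring of $N>4k+2$ units, with $s(i)=i+k+1$. Then $\mathcal H_1$ joins units within distance $2k+1$, and $\mathcal H_2$ has no edges. Hence $n_{\rm c}=\lfloor N/(2k+2)\rfloor$ and $n_{\rm d}=n_{\rm v}=N$.

**Example 2 (cont.).** Both sight graphs equal the network $\mathcal G$.

## 4. Graph-weighted tests

### 4.1. Main method and test validity

The weights allow us to add up evidence from units that could never be focal together.

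**Proposition 1.** *Use fair coins and put $x_i=Z_{s(i)}Y_i$, where the outcomes are square integrable. Then $Ex_i=0$ and*

$$E\Big(\sum_i w_ix_i\Big)^2\le\sum_i w_i\,EY_i^2$$

*in each of two cases: $Y$ follows a distributional null and $w$ is feasible for $n_{\rm d}$, or $Y$ follows a potential-outcome null and $w$ is feasible for $n_{\rm v}$.*

Let $\psi_L$ clip its argument to $[-L,L]$, and let $\beta\in(0,1)$ be a target Type II error.

**Procedure 1.** Choose $n\in\{n_{\rm c},n_{\rm d},n_{\rm v}\}$ and corresponding optimal weights $w$.

1. Draw $Z$ by fair coins, and set $L=1+2/\sqrt\beta$.
2. Compute $T=n^{-1/2}\sum_i w_iZ_{s(i)}\psi_L(Y_i)$.
3. Reject if $T\ge L/\sqrt\alpha$.

By Proposition 1 and Chebyshev's inequality, the test is valid for $n=n_{\rm v}$ and distributionally valid for $n=n_{\rm d}$.

For $n=n_{\rm c}$ it is a conditional test. Take $U$ to be the support of $w$ and condition on $Z_{\mathcal N(U)}$. The sources of $U$ lie outside $\mathcal N(U)$, so the left side of (3) is the rejection probability under a constant schedule.

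### 4.2. Comparison to related work

Puelz et al. (2022) and Yanagi and Sei (2022) approximate the power within a given biclique. Zhong (2024) constructs unconditional tests from pairwise comparisons. Gao et al. (2026) give a consistent test of no interference against a linear-in-means model. These papers do not determine the best attainable power against (2), and our bounds apply to any test that is valid in finite samples.

Kandiros et al. (2026) and Karwa and Airoldi (2026) bound the minimax risk for *estimating* exposure contrasts. The conflict graph of Kandiros et al. records which potential outcomes can be observed together, and differs from the sight graphs. Jagadeesan et al. (2020) study designs for additive own effects.

Several of our ideas come from other fields. The parity and exclusion strategies in the proofs are adapted from hat-guessing games (Ebert, 1998; Butler et al., 2008), where the role of cliques was studied by Feige (2010). Theorem 2 uses linear index coding (Bar-Yossef et al., 2011) on graphs of the type introduced by Peeters (1996). The two nulls in Definition 1 correspond to local and no-signalling models in the theory that began with Bell (1964). The same three invariants appear, in different roles, in Cabello et al. (2014).

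## 5. Power of valid and conditional tests

### 5.1. Theoretical results for statistical power

Let $O_i=\{k:\mathcal M_k\cap\mathcal M_i\ne\emptyset\}$ be the set of units that *overlap* unit $i$. Let $D$ be the largest fractional clique cover number of a subgraph $\mathcal H_2[O_i]$. It measures the effective sample size of one locality, and it can stay bounded while neighborhoods grow.

**Theorem 1.** *Let $(\Pi,n)$ be any of $(\Pi_{\rm c},n_{\rm c})$, $(\Pi_{\rm d},n_{\rm d})$, $(\Pi_{\rm v},n_{\rm v})$.*

*(a) For all neighborhoods, sources and $\tau$,*

$$\Pi(\tau)\le\Phi(\tau\sqrt n-q_\alpha).$$

*(b) If $\min(\tau,1)^2\,n\ge 81/(\alpha\beta)$, then Procedure 1 has power at least $1-\beta$ against every baseline of the relevant type, local or not.*

*(c) Along any sequence of problems with $D^4/n\to0$ and $\tau\sqrt n\to h<\infty$,*

$$\Pi(\tau)\to\Phi(h-q_\alpha),$$

*and fair coins attain this limit.*

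By parts (a) and (b), the smallest detectable effect has order $n^{-1/2}$ on every network with $n\geq 81/(\alpha\beta)$. Part (c) gives the power of a $z$-test on $n$ independent observations. Ratios of effective sample sizes are therefore exact asymptotic relative efficiencies for worst-case power.

### 5.2. Independent noise and small significance levels

The least favorable baselines in Theorem 1 are correlated. However, the requirement of validity limits power even when the noise is independent.

**Proposition 2.** *Suppose that the sources are distinct and the baseline is i.i.d. standard normal. Under any design, every valid test has power at most $\alpha(1-\delta)^{-n_{\rm v}}$, where $\delta=2\Phi(\tau)-1\le\tau$.*

In this model, a fixed effect can therefore be detected with both error probabilities tending to zero if and only if $n_{\rm v}\to\infty$.

Theorem 1(b) asks for a sample size proportional to $1/\alpha$, where a normal approximation would suggest $\log(1/\alpha)$. This dependence is necessary up to a logarithm.

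**Theorem 2.** *For every $\alpha\le1/8$ there are arbitrarily large problems, and effects $\tau\le1$, with*

$$\tau^2n_{\rm v}\ge\frac1{640\,\alpha\log_2(1/\alpha)},$$

*in which every valid test under every design has power at most $1/2$ against the i.i.d. standard normal baseline.*

In particular, Theorem 1(c) fails without some condition like the one on $D$.

### 5.3. Computation and power

Feasible weights with total at least $(1-\varepsilon)n_{\rm d}$ can be found in polynomial time by semidefinite programming (Grötschel et al., 1988). Since $n_{\rm d}\ge n_{\rm c}$, Procedure 1 then matches or beats the detection rate of the best conditional test under the best design. It never enumerates assignments. The other two benchmarks are out of reach.

**Theorem 3.** *Fix $\alpha$, $\gamma>0$ and $0<\varepsilon<1/3$. Consider Example 2 with the i.i.d. standard normal baseline and $\tau=N^{-\varepsilon}$. Consider randomized polynomial-time procedures that read the network, draw an assignment, read the outcomes and decide. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$:*

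*(a) no procedure that is valid on every network has power at least $\alpha+\gamma$ on all large networks with $n_{\rm v}\ge N^{1-\varepsilon}$;*

*(b) no procedure that is a conditional test on every network has power at least $\alpha+\gamma$ on all large networks with $n_{\rm c}\ge N^{1-\varepsilon}$.*

On these networks, tests of the stated kind exist that detect effects of order $N^{-(1-\varepsilon)/2}$. On the networks in (b), the polynomial-time unconditional test does so too.

## 6. Application to network and spatial interference: The cost of conditioning

We now evaluate the efficiency $n_{\rm c}/n_{\rm v}$ of conditioning. On the ring of Example 1 it tends to $1/(2k+2)$. In Example 2 it depends on the geometry of the network.

**Corollary 1.** *In Example 2, the following hold.*

*(a) $n_{\rm c}=n_{\rm v}$ for every choice of the subset of units whose outcomes are recorded if and only if $\mathcal G$ is a perfect graph.*

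*(b) Let the units be the points of $\delta\mathbb Z^d\cap[0,R]^d$, adjacent when their distance is at most one. As $R\to\infty$ and $\delta\to0$, Theorem 1(c) applies, and $n_{\rm c}/n_{\rm v}$ tends to the optimal sphere packing density $\Delta_d$. In the plane this is $\pi/\sqrt{12}\approx0.907$.*

*(c) Let $\mathcal G$ be a uniformly random graph. With probability tending to one, $n_{\rm c}\sim2\log_2N$, $\ n_{\rm d}\asymp\sqrt N$, and $n_{\rm v}\ge(1-o(1))N/(2\log_2N)$.*

Part (a) covers disjoint fully connected clusters, trees, bipartite networks and units on a line. In part (c), conditional tests need effects of order $(\log N)^{-1/2}$. The polynomial-time test needs order $N^{-1/4}$, and order $(\log N/N)^{1/2}$ suffices for the best valid test. The gap between the last two rates shows that assuming potential outcomes exist can raise the effective sample size by a polynomial factor.

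## 7. Extension to general linear spillovers

We now fix fair coins and replace (2) by

$$Y_i=G_i+\tau\sum_jB_{ij}Z_j. \tag{6}$$

Here $B$ is any known matrix with $B_{ij}=0$ for $j\in\mathcal N_i$, scaled so that its rows have Euclidean norm at most one. In this section a baseline is any potential-outcome null with $P(|G_i|>y\mid Z)\le2e^{-y^2/2}$ for all $y>0$. It need not be local.

Think of $a\in\mathbb R^J$ as defining an index $\langle a,Z\rangle$, such as a market price. The variance of the part of this index that unit $i$ cannot see is

$$|a|_i^2=\sum_{j\notin\mathcal N_i}a_j^2.$$

**Definition 4 (Index cover).** An index cover of $B$ is a finite family of weights $\lambda_t\ge0$, indices $a_t\in\mathbb R^J$ and loadings $c_t\in\mathbb R^N$ such that, for every unit $i$,

$$c_{ti}=0\text{ unless }|a_t|_i\le1,\qquad \sum_t\lambda_tc_{ti}^2\le1,\qquad B_{ij}=\sum_t\lambda_tc_{ti}a_{tj}\ \text{ for } j\notin\mathcal N_i.$$

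The *index cover number* $\kappa(B)$ is the infimum of $\sum_t\lambda_t$.

In the single-source case, the cover (4) is an index cover with $a_K=1_{s(K)}$ and $c_K=1_K$. In general, $\sqrt\kappa$ is a norm on the matrices that vanish on the neighborhoods (Appendix D). Hence there is a matrix $W$, also vanishing on the neighborhoods, with

$$\langle W,B\rangle=\sqrt{\kappa(B)},\qquad \langle W,B'\rangle\le\sqrt{\kappa(B')}\ \text{ for all such } B'. \tag{7}$$

**Procedure 2.** Put $\ell=2\log_2(4N)$ and $L=2\sqrt{2\log(8N/\beta)}$. Reject if

$$\sum_i(WZ)_i\,\psi_L(Y_i)\ge6L\sqrt{\ell/\alpha}.$$

**Theorem 4.** *For all neighborhoods and every pattern $B$, the following hold under fair coins.*

*(a) For each $\varepsilon\in(0,1)$ there is a baseline against which every valid test has power at most*

$$\Phi\Big(2\tau\sqrt{\kappa(B)\log(6N^2J/\varepsilon)}-q_\alpha\Big)+\varepsilon.$$

*(b) Procedure 2 is valid. If $\tau\le1$ and $\tau^2\kappa(B)\ge C\log^2(2N)$, where $C$ depends only on $\alpha$ and $\beta$, then it has power at least $1-\beta$ against every baseline.*

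Thus $\kappa(B)$ is the effective sample size up to logarithmic factors, with no condition on degrees or on the number of sources. The main step is a variance inequality (Lemma 3), which reduces arbitrary nonlinear interference within neighborhoods to linear indices.

The test can be computed efficiently when neighborhoods have small intersections, however large the neighborhoods are. Let $\kappa_0(B)$ be the value of the semidefinite program

$$\min\Big\{\operatorname{tr}X':\ \begin{pmatrix}X&B'\\B'^\top&X'\end{pmatrix}\succeq0,\ \ X_{ii}\le1,\ \ B'_{ij}=B_{ij}\text{ for } j\notin\mathcal N_i\Big\}.$$

**Proposition 3.** *If $|\mathcal N_i\cap\mathcal N_k|\le r$ for all $i\ne k$, then $\kappa_0(B)/(r+2)\le\kappa(B)\le\kappa_0(B)$.*

A matrix satisfying (7) for $\kappa_0$, divided by $\sqrt{r+2}$, can then replace $W$ in Procedure 2. The test stays valid, and the condition in Theorem 4(b) grows by a factor of at most $r+2$.

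## 8. Concluding remarks

For hypotheses on the extent of interference and additive single-source effects, we have determined the cost of conditioning, an optimal design, and limits on efficient computation. For general linear spillovers, we have determined the detection rate under fair coins up to logarithms.

Several questions remain open. First, Theorem 4 does not optimize the design, and correlated designs can help when a unit has many sources. Second, we have not treated contrasts between two exposure levels. Finally, the constants in Procedures 1 and 2 are conservative, and our proof of Theorem 1(c) does not say how small $D^4/n$ must be for its test to be valid. Explicit, sharper constants would be useful in practice.

## Appendix A. Proofs of the main results

Write $z^S=\prod_{j\in S}z_j$ and $\hat F(S)=E\{F(Z)Z^S\}$. Under fair coins and any distributional null, Definition 1 gives

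$$j\notin\mathcal N(U)\quad\Longrightarrow\quad Z_j\ \text{is independent of}\ (Y_U,Z_{-j}). \tag{8}$$

### A.1. Proof of Proposition 1

By (8), $Ex_i=0$. If $k$ does not see $i$, then (8) with $U=\{i,k\}$ and $j=s(i)$ gives $Ex_ix_k=0$. So $\Gamma=Exx^\top$ vanishes on the nonadjacent pairs of $\mathcal H_2$. In the first case,

$$w^\top\Gamma w\le\langle X,\Gamma\rangle=\sum_iw_i\Gamma_{ii}.$$

In the second case, condition on the schedule. Then $\hat x_i(S)=0$ unless $i$ belongs to $K_S=\{i:s(i)\in S\subseteq\mathcal M_i\}$. Each $K_S$ is a clique of $\mathcal H_2$. Parseval's identity and the Cauchy–Schwarz inequality give

$$E\Big(\sum_iw_ix_i\Big)^2=\sum_S\Big(\sum_{i\in K_S}w_i\hat x_i(S)\Big)^2\le\sum_S\sum_iw_i\hat x_i(S)^2=\sum_iw_iEY_i^2.\qquad\square$$

### A.2. Proof of Theorem 1(a)

**Lemma 1.** *Let $\xi$ be a finite or countable sequence of independent standard normal variables, independent of $Z$, and let $\|h(z)\|\le r$ for all $z$. If $0\le\varphi\le1$ and $E\varphi(Z,\xi)\le\alpha$, then $E\varphi(Z,\xi+h(Z))\le\Phi(r-q_\alpha)$.*

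*Proof.* Add a coordinate that $\varphi$ ignores, so that $\|h(z)\|=r$ for all $z$. The likelihood ratio of the shifted law is $\exp\{\langle h(Z),\xi\rangle-r^2/2\}$. The statistic $\langle h(Z),\xi\rangle$ is $N(0,r^2)$ before the shift and $N(r^2,r^2)$ after it. Apply the Neyman–Pearson lemma. $\square$

**Valid tests.** With $\lambda$ from (4), take

$$G_i(z)=\sum_{K\ni i}\sqrt{\lambda_K}\,\xi_K\,z^{s(K)\setminus\{s(i)\}}.$$

For $i\in K$ we have $s(K)\setminus\{s(i)\}\subseteq\mathcal N_i$, so this schedule satisfies (1). It has unit variance. It is also local, because units in a common clique overlap.

Shifting each $\xi_K$ by $\tau\sqrt{\lambda_K}\,z^{s(K)}$ adds exactly $\tau z_{s(i)}$ to every $G_i(z)$. The shift has norm $\tau\sqrt{n_{\rm v}}$. Lemma 1 gives the bound, whatever the design.

**Distributionally valid tests.** With $A$ from (5), let $\eta\sim N(0,I-A/n_{\rm d})$ be independent of a scalar $\xi$, and take

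$$G_i=z_{s(i)}\big(\xi/\sqrt{n_{\rm d}}+\eta_i\big).$$

The variances are one, and nonadjacent units are uncorrelated. For adjacent $i,k$, the covariance is a constant times $z_{s(i)}z_{s(k)}$. This product is either one or a function of $z_{\mathcal N_i\cup\mathcal N_k}$. Hence this Gaussian kernel is a local distributional null. Shifting $\xi$ by $\tau\sqrt{n_{\rm d}}$ produces (2), and Lemma 1 applies.

**Conditional tests.** Take $G_i=\xi_{s(i)}$, which is a local potential-outcome null. Condition on $C=(U,\mathcal Z)$ and put $F=s(U)\setminus\mathcal N(U)$. Choosing one focal unit for each source in $F$ gives an independent set of $\mathcal H_1$, so $|F|\le n_{\rm c}$.

The focal sources outside $F$ are constant on $\mathcal Z$. Therefore the vector

$$y_i=\xi_{s(i)}+\tau Z_{s(i)}1\{s(i)\notin F\},\qquad i\in U,$$

is independent of $Z$ given $C$. By (3), the test rejects on $y_U$ with conditional probability at most $\alpha$. The actual data arise by shifting $\xi_j$ by $\tau Z_j$ for $j\in F$. Apply Lemma 1 given $C$, and average over $C$. $\square$

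### A.3. Proof of Theorem 1(b)

The statistic $T$ is nondecreasing in $\tau$, so assume $\tau\le1$. For $z=\pm1$ write $\psi_L(y+\tau z)=\psi^0(y)+z\psi^1(y)$. Since $\psi_L$ is odd, nondecreasing and 1-Lipschitz,

$$|\psi^0(y)|\le\min(|y|,L),\qquad \tau1\{|y|\le L-1\}\le\psi^1(y)\le\tau.$$

Then $T=T^0+T^1$, where

$$T^0=n^{-1/2}\sum_iw_iZ_{s(i)}\psi^0(G_i),\qquad T^1=n^{-1/2}\sum_iw_i\psi^1(G_i). \tag{9}$$

Proposition 1 gives $E(T^0)^2\le1$, so $T^0\ge-\sqrt{2/\beta}$ with probability at least $1-\beta/2$.

The expected total weight of the units with $|G_i|>L-1$ is at most $n\beta/4$. By Markov's inequality, $T^1\ge\tau\sqrt n/2$ with probability at least $1-\beta/2$. When both events occur the test rejects, because

$$\frac L{\sqrt\alpha}+\sqrt{\frac2\beta}\le\frac{3+\sqrt2}{\sqrt{\alpha\beta}}\le\frac{\tau\sqrt n}2.\qquad\square$$

### A.4. Proof of Theorem 1(c)

Use fair coins and optimal weights. The total weight of each $O_i$ is at most $D$. Fix $\varepsilon>0$ and $L>1$, and put $\sigma^2=1+2\varepsilon$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to one on $[-1-\varepsilon,1+\varepsilon]$, and zero outside $[-\sigma^2,\sigma^2]$.

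Let $S_i\subseteq O_i$ be the set of units that see $i$, which includes $i$. With an independent standard normal $\zeta$, define for a vector $x$

$$T=\frac1{\sqrt n}\sum_iw_ix_i,\qquad V=\frac1n\sum_i\sum_{k\in S_i}w_iw_kx_ix_k,\qquad \tilde T=T+\zeta\sqrt{(\sigma^2-V)_+}.$$

**Lemma 2.** *Suppose $D^4/n\to0$, and let $x_i=Z_{s(i)}Y_i$ under any sequence of distributional nulls with $|Y_i|\le L$. For every real $c$,*

$$E\big[\chi(V)1\{\tilde T\ge c\}\big]-\Phi(-c/\sigma)\,E\chi(V)\to0.$$

*Proof.* We use the local argument of Stein (1972). Let $T_i,V_i$ be obtained by setting $x_k=0$ for all $k\in S_i$. Then $|T-T_i|\le LD/\sqrt n$ and $|V-V_i|\le2L^2D^2/n$. By (8), $Z_{s(i)}$ is independent of $(Y_i,T_i,V_i)$. So $E\{x_if(T_i,V_i)\}=0$ for every bounded $f$.

If $f$ also has bounded first and second derivatives, then

$$f(T,V)-f(T_i,V_i)=(T-T_i)\,\partial_tf(T,V)+O(D^2/n).$$

Multiply by $w_ix_i/\sqrt n$, sum over $i$ and take expectations:

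$$E\{Tf(T,V)-V\partial_tf(T,V)\}=O(D^2/\sqrt n).$$

For $f(t,v)=\chi(v)e^{\mathrm iut+u^2v/2}$, the left side equals $-\mathrm i\,\frac{d}{du}Ef(T,V)$. The error is uniform for bounded $u$. Integrating from $u=0$ gives $Ef(T,V)=E\chi(V)+o(1)$. Integrating out $\zeta$, we obtain

$$E\{\chi(V)e^{\mathrm iu\tilde T}\}=e^{-u^2\sigma^2/2}E\chi(V)+o(1).$$

Apply Lévy's continuity theorem along subsequences on which $E\chi(V)$ converges. $\square$

Now take $x_i=Z_{s(i)}\psi_L(Y_i)$, and reject with probability $\chi(V)1\{\tilde T\ge\sigma q_\alpha+\varepsilon\}$.

*Validity.* Lemma 2 holds for every sequence of nulls. Hence the supremum of the size over all distributional nulls is eventually below $\alpha$. For $n=n_{\rm c}$ the test is then conditional, by the argument in Section 4.1.

*Power.* Let $T^0,V^0,\tilde T^0$ be computed from $x_i^0=Z_{s(i)}\psi^0(G_i)$. Lemma 2 applies to them. Since $Ex_i^0x_k^0=0$ for $k\notin S_i$, Proposition 1 gives $EV^0=E(T^0)^2\in[0,1]$.

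By locality, $x_i^0x_k^0$ and $x_{i'}^0x_{k'}^0$ are independent unless a member of one pair overlaps a member of the other. The pairs in $V^0$ have total weight at most $nD$, and those linked to a given pair have total weight at most $4D^2$. Thus $\operatorname{var}V^0\le4L^4D^3/n\to0$. Also $|V-V^0|\le2L\tau D\to0$. So $\chi(V)$ and $\chi(V^0)$ tend to one in probability.

The term $T^1$ in (9) has mean at least $\tau\sqrt n\{1-(L-1)^{-2}\}$ and variance at most $\tau^2D\to0$. Since $\tilde T=\tilde T^0+T^1+o_P(1)$, the lower limit of the power is at least

$$\Phi\Big(\frac{h\{1-(L-1)^{-2}\}-\varepsilon}{\sigma}-q_\alpha\Big)$$

along every sequence of baselines. Let $L\to\infty$ and $\varepsilon\to0$, and combine with part (a). $\square$

## Appendix B. Independent noise and computation

### B.1. Proof of Proposition 2

The laws $N(\pm\tau,1)$ are at total variation distance $\delta$. So we can write $N(t\tau,1)=(1-\delta)P_0+\delta P_t$ for $t=\pm1$.

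With $\lambda$ from (4), mark each pair $(K,b)$, where $b\in\{-1,1\}^{s(K)}$, independently with probability $1-(1-\delta)^{\lambda_K}$. Say that unit $i$ *excludes* the value $t$ if setting $z_{s(i)}=t$ makes $(K,z_{s(K)})$ a marked pair for some $K\ni i$. This depends on $z$ only through $z_{\mathcal N_i}$.

Draw in advance, independently for each unit, one value from each of $P_0,P_1,P_{-1}$. The unit reports its $P_t$ value if it excludes $-t$ and not $t$. Otherwise it reports its $P_0$ value. This is a random schedule satisfying (1).

Fix $z$. With probability $(1-\delta)^{n_{\rm v}}$, none of the pairs $(K,z_{s(K)})$ is marked. On that event, no unit excludes the true value of its source, and each excludes the false value with probability $\delta$. These exclusions are independent, because distinct sources involve distinct pairs. The outcomes then have exactly the law of the alternative.

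For every $z$, the null law is therefore at least $(1-\delta)^{n_{\rm v}}$ times the alternative law. The bound follows. $\square$

### B.2. Proof of Theorem 2

*The problem.* Put $r=\lfloor\log_2(1/(4\alpha))\rfloor\ge1$ and take any integer $m\ge1$. For every pair $e=(u_e,v_e)\in\mathbb F_2^r\times\mathbb F_2^r$ with $u_e\cdot v_e=1$, create a group of $m$ units. There are $(2^r-1)2^{r-1}$ groups. Each unit is its own source. The neighborhood of a unit in group $e$ consists of all groups $e'\ne e$ with $u_e\cdot v_{e'}=1$.

A clique of $\mathcal H_2$ has at most one unit per group, and $u_e\cdot v_{e'}=1$ for all of its groups $e,e'$. If its vectors $u_e$ span a space of dimension $p$, then it has at most $2^{p-1}$ distinct $u_e$ and at most $2^{r-p}$ distinct $v_e$. So cliques have size at most $2^{r-1}$, and $n_{\rm v}\ge m(2^r-1)$.

Take $\tau^2=1/(40rm)$. Since $2^r>1/(8\alpha)$, the product $\tau^2n_{\rm v}$ is as large as claimed.

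*One bit nearly produces the effect.* Let $z_e$ be the treatments of group $e$, and let $\Lambda$ be the density of $N(\tau z_e,I_m)$ relative to $N(0,I_m)$. Let $\bar\Lambda$ be $\Lambda$ clipped to $[1/2,3/2]$. Draw independent $\xi_e^0,\xi_e^1\sim N(0,I_m)$. Using an independent uniform variable, set a bit $b_e=b_e(z_e)$ to one with probability $\{1+\bar\Lambda(\xi_e^1)-\bar\Lambda(\xi_e^0)\}/2$.

Then $\xi_e^{b_e}$ has relative density $\bar\Lambda+1-E\bar\Lambda$. Its total variation distance from $N(\tau z_e,I_m)$ is at most

$$E|\Lambda-\bar\Lambda|\le E[\Lambda1\{\Lambda>3/2\}]+P(\Lambda<1/2)\le2\Phi\Big(\!-\frac{\sqrt{40r}}3\Big)\le8^{-r}.$$

Here we used that $\log\Lambda$ is normal with variance $1/(40r)$ and mean $\pm1/(80r)$ under the two laws. Summed over the groups, the distance is at most $1/4$.

*Every group learns its bit with probability $2^{-r}$.* Draw $\omega$ uniformly from $\mathbb F_2^r$. Let group $e$ report $\xi_e^{\hat b_e}$, where

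$$\hat b_e=u_e\cdot\omega+\sum_{e'\ne e}(u_e\cdot v_{e'})\,b_{e'}\pmod 2.$$

This schedule satisfies (1). For each $z$, the event $\omega=\sum_eb_ev_e$ has probability $2^{-r}$ and is independent of the other randomness. On this event $\hat b_e=b_e$ for all $e$. So every valid test has power at most $2^r\alpha+1/4\le1/2$. $\square$

### B.3. Proof of Theorem 3

Zuckerman (2007) shows that, for each $\eta>0$, it is NP-hard to distinguish graphs with independence number at most $N^\eta$ from those with independence number at least $N^{1-\eta}$. The same holds for the chromatic number, and hence, by complementation, for the clique cover number. The clique cover number lies between $n_{\rm v}$ and $(1+\log N)n_{\rm v}$ (Lovász, 1975). So for either $n=n_{\rm v}$ or $n=n_{\rm c}$, it is NP-hard to distinguish $n\le N^{\varepsilon/2}$ from $n\ge N^{1-\varepsilon}$.

Suppose that a procedure as in (a) or (b) exists. When $n\le N^{\varepsilon/2}$, its power is at most $\alpha+o(1)$. In case (a) this follows from Proposition 2. In case (b) it follows from Appendix A.2, whose baseline for conditional tests is i.i.d. when the sources are distinct. When $n\ge N^{1-\varepsilon}$, its power is at least $\alpha+\gamma$.

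The procedure reads polynomially many digits of the outcomes, and these can be simulated with negligible error. Repeated simulation therefore estimates its power, and distinguishes the two cases in randomized polynomial time. $\square$

## Appendix C. Proof of Corollary 1

(a) Recording a subset of the outcomes gives an induced subgraph. In a perfect graph, every induced subgraph has equal independence and clique cover numbers, so $n_{\rm c}=n_{\rm v}$. Conversely, $n_{\rm v}$ is at least the number of vertices divided by the clique number. Equality therefore forces the product of the independence and clique numbers of each induced subgraph to be at least its order. This property characterizes perfect graphs (Lovász, 1972).

(b) Let $b$ be the volume of a ball of diameter one. An independent set gives a packing of such balls. Conversely, points at mutual distances above $1+2\delta\sqrt d$ round to an independent set of the grid. Hence $n_{\rm c}\sim\Delta_dR^d/b$.

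The units in a ball of diameter one form a clique. Giving the ball centered at $x$ the weight $dx/b$ covers every unit once, so $n_{\rm v}\le(R+1)^d/b$. Each $O_i$ lies in a ball of radius two, so the same cover gives $D\le5^d$.

The grid cells of a clique form a set of diameter at most $1+\delta\sqrt d$. By the isodiametric inequality, a clique has at most $b(1+\delta\sqrt d)^d/\delta^d$ units. Since $N\sim(R/\delta)^d$, we obtain $n_{\rm v}\sim R^d/b$.

(c) The clique and independence numbers of a uniformly random graph are both asymptotic to $2\log_2N$. Its Lovász number has order $\sqrt N$ (Juhász, 1982). $\square$

## Appendix D. General linear spillovers

### D.1. The index cover norm

Using one index per row shows $\kappa(B)\le\|B\|_F^2$. Replacing $(\lambda,c)$ by $(\theta^2\lambda,c/\theta)$ shows $\kappa(\theta B)=\theta^2\kappa(B)$. Mixing two covers shows that $\{\kappa\le1\}$ is convex. The Cauchy–Schwarz inequality gives $\|B_i\|^2\le\kappa(B)$ for each row $B_i$. So $\sqrt\kappa$ is a norm.

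We record three consequences of the inequality in (7). First, for every random vector $a$ with finite support,

$$\sum_i\Big(E\big[\langle W_i,a\rangle^2\,1\{|a|_i\le1\}\big]\Big)^{1/2}\le1. \tag{10}$$

To see this, let $\lambda$ be the law of $a$. Let $c_i$ be $\langle W_i,a\rangle1\{|a|_i\le1\}$, scaled to unit second moment when it is nonzero. This cover has total weight one, and the left side of (10) is the inner product of $W$ with the matrix it covers.

Second, taking $a=W_I/\|W_I\|$ for a uniformly random unit $I$, with $0/0=0$, gives

$$\sum_i\|W_i\|\le\sqrt N. \tag{11}$$

Third, let $X$ be a $J\times J$ matrix with $\|X\|_F\le1$. Over its nonzero rows $X_t$, put $\lambda_t=\|X_t\|^2$, $a_t=X_t/\|X_t\|$ and $c_{ti}=B_{it}/\|X_t\|$. This covers the entries of $BX$ outside the neighborhoods, so $\langle W,BX\rangle\le1$. Hence

$$\|B^\top W\|_F\le1. \tag{12}$$

### D.2. The variance inequality

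**Lemma 3.** *Suppose that $g_i$ depends only on $z_{\mathcal N_i}$ and that $Eg_i(Z)^2\le1$ for all $i$. Then*

$$E\Big\{\sum_i(WZ)_i\,g_i(Z)\Big\}^2\le36\,\ell.$$

*Proof.* Fix a function $F$ with $EF(Z)^2=1$. For a set $A$ of treatments, define $u_A\in\mathbb R^J$ by $u_A(j)=\hat F(A\cup\{j\})$ for $j\notin A$, and $u_A(j)=0$ otherwise. Since $W_i$ vanishes on $\mathcal N_i$,

$$E\Big\{F\sum_i(WZ)_ig_i\Big\}=\sum_i\sum_{A\subseteq\mathcal N_i}\hat g_i(A)\langle W_i,u_A\rangle\le\sum_i\gamma_i,\qquad \gamma_i^2=\sum_{A\subseteq\mathcal N_i}\langle W_i,u_A\rangle^2.$$

It suffices to show that $\sum_i\gamma_i\le6\sqrt\ell$. We do this by converting $F$ into a random index.

*Step 1: The index.* Draw a set $S$ with probability $\hat F(S)^2$, and let $R$ be a uniformly random subset of $S$. The probability of a given $R$ is $p_R=\sum_{S\supseteq R}2^{-|S|}\hat F(S)^2$. With independent random signs $\epsilon_A$, put

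$$a=p_R^{-1/2}\sum_{A\supseteq R}\epsilon_A2^{-|A|/2}u_A.$$

If $p_R=0$, then $u_A=0$ for all $A\supseteq R$, so such sets can be ignored. Define

$$b_i(R)=E\{\langle W_i,a\rangle^2\mid R\},\qquad m_i(R)=E\big(|S\setminus\mathcal N_i|\,\big|\,R\big).$$

Summing over the sets $R\subseteq A\cap\mathcal N_i$ gives

$$E[b_i(R)1\{R\subseteq\mathcal N_i\}]=\sum_A2^{-|A\setminus\mathcal N_i|}\langle W_i,u_A\rangle^2\ge\gamma_i^2. \tag{13}$$

Writing $S=A\cup\{j\}$ gives

$$E(|a|_i^2\mid R)=p_R^{-1}\sum_{S\supseteq R}2^{1-|S|}\hat F(S)^2\,|S\setminus(R\cup\mathcal N_i)|\le2m_i(R). \tag{14}$$

*Step 2: Large values of $m_i$ contribute little.* We have $P(R\subseteq\mathcal N_i\mid S)=2^{-|S\setminus\mathcal N_i|}$. By Jensen's inequality,

$$E\big[2^{m_i(R)}1\{R\subseteq\mathcal N_i\}\big]\le E\big[2^{|S\setminus\mathcal N_i|}1\{R\subseteq\mathcal N_i\}\big]=1.$$

By (14), $b_i\le2\|W_i\|^2m_i$. Since $\ell\ge4$, we have $\ell\le2^{\ell/2}$, and $m\le\ell\,2^{m-\ell}$ for $m\ge\ell$. Therefore

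$$E\big[b_i1\{R\subseteq\mathcal N_i,\ m_i>\ell\}\big]\le2\ell\,2^{-\ell}\|W_i\|^2\le\|W_i\|^2/N. \tag{15}$$

*Step 3: Otherwise unit $i$ nearly sees the index.* Any two linear forms $X,X'$ in independent signs satisfy $EX^2X'^2\le3\,EX^2\,EX'^2$. When $m_i(R)\le\ell$, this and (14) give

$$E\{\langle W_i,a\rangle^2|a|_i^2\mid R\}\le6\ell\,b_i.$$

So the event $|a|_i^2>12\ell$ contributes at most half of $b_i$, and

$$E[b_i1\{m_i\le\ell\}]\le2E\big[\langle W_i,a\rangle^21\{|a|_i^2\le12\ell\}\big]. \tag{16}$$

Combine (13), (15) and (16), take square roots, and sum over $i$. Applying (10) to $a/\sqrt{12\ell}$ and using (11), we obtain $\sum_i\gamma_i\le\sqrt{24\ell}+1\le6\sqrt\ell$. $\square$

### D.3. Proof of Theorem 4(b)

Under any fixed null schedule, Lemma 3 bounds the second moment of the statistic by $36L^2\ell$. Chebyshev's inequality gives validity.

Under (6), Hoeffding's inequality and a union bound show that all $|G_i|$ and $|(BZ)_i|$ are at most $L/2$ with probability at least $1-\beta/2$. On this event the statistic equals

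$$\sum_i(WZ)_i\psi_L(G_i)+\tau Z^\top W^\top BZ.$$

Unconditionally, the first term has mean zero and variance at most $36L^2\ell$, by Lemma 3 applied given the baseline schedule. The second has mean $\tau\sqrt{\kappa(B)}$, and by (12) its variance is at most $2\|B^\top W\|_F^2\le2$. Their sum has standard deviation at most $7L\sqrt\ell$. By Chebyshev's inequality, the power is at least $1-\beta$ once

$$\tau\sqrt{\kappa(B)}\ge L\sqrt\ell\,\big(6/\sqrt\alpha+7\sqrt{2/\beta}\big).$$

The square of the right side is at most $C\log^2(2N)$. $\square$

### D.4. Proof of Theorem 4(a)

Assume $B\ne0$ and take a cover with $\sum_t\lambda_t\le2\kappa(B)$. Its constraints and total weight involve at most $NJ+N+1$ linear functions of $\lambda$. By Carathéodory's theorem we may assume that it has at most $3NJ$ terms.

Put $\rho^2=2\log(6N^2J/\varepsilon)$, $A_t=\langle a_t,z\rangle$ and $A_{ti}=\sum_{j\in\mathcal N_i}a_{tj}z_j$. By Hoeffding's inequality, with probability at least $1-\varepsilon$ the assignment satisfies

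$$|A_t-A_{ti}|\le\rho\quad\text{whenever } c_{ti}\ne0. \tag{17}$$

For odd $k\ge1$, let $\mu_k=8/(\pi k)^2$ and $\theta_k=(-1)^{(k-1)/2}k\pi/(2\rho)$. Then $\sum_k\mu_k=1$, and the Fourier series of the triangle wave gives

$$x=\rho\sum_k\mu_k\sin(\theta_kx)\qquad\text{for }|x|\le\rho.$$

With independent standard normal $\xi_{tk},\xi'_{tk}$, take the baseline

$$G_i(z)=\sum_{t,k}\sqrt{\lambda_t\mu_k}\;c_{ti}\big\{\xi_{tk}\cos(\theta_kA_{ti})-\xi'_{tk}\sin(\theta_kA_{ti})\big\}.$$

It satisfies (1), and each $G_i(z)$ is centered normal with variance at most one.

Shift $(\xi_{tk},\xi'_{tk})$ by $\tau\rho\sqrt{\lambda_t\mu_k}\,(\sin(\theta_kA_t),\cos(\theta_kA_t))$. The shift has norm at most $\tau\rho\sqrt{2\kappa(B)}$. When (17) holds, it adds to $G_i(z)$ the amount

$$\tau\sum_t\lambda_tc_{ti}\,\rho\sum_k\mu_k\sin\{\theta_k(A_t-A_{ti})\}=\tau\sum_t\lambda_tc_{ti}(A_t-A_{ti})=\tau(Bz)_i.$$

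So the shifted data equal the data in (6), except with probability at most $\varepsilon$. Lemma 1 completes the proof. $\square$

### D.5. Proof of Proposition 3

Write a feasible matrix for $\kappa_0$ as a sum of rank-one terms $\lambda_t(c_t,a_t)(c_t,a_t)^\top$. Drop the terms with $a_t=0$ and scale the others so that $\|a_t\|=1$. The result is an index cover of total weight $\operatorname{tr}X'$, so $\kappa\le\kappa_0$.

Conversely, take an index cover, drop the terms with $c_t=0$, and put $K_t=\{i:c_{ti}\ne0\}$. Setting $a_t$ to zero on $\bigcap_{i\in K_t}\mathcal N_i$ leaves a cover of $B$. This intersection equals the intersection of at most $r+2$ of the neighborhoods. Indeed, any two of them leave at most $r$ elements, and each further neighborhood that is needed removes at least one.

Summing $|a_t|_i^2\le1$ over these units gives $\|a_t\|^2\le r+2$. Hence $\sum_t\lambda_t(c_t,a_t)(c_t,a_t)^\top$ is feasible for $\kappa_0$, with $\operatorname{tr}X'\le(r+2)\sum_t\lambda_t$. $\square$
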